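\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\J}{\mathsf J}
\newcommand{\kk}{\mathsf k}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\ww}{\mathsf w}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\negl}{\mathrm{negl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
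\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Solitary waves with arbitrary distinct speeds]
{Stability of sums of solitary waves with arbitrary distinct speeds for (gDNLS) in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove orbital and asymptotic stability in $H^1(\R)$ of sums of $N$ solitary waves of the generalized derivative Schr\"odinger equation (gDNLS), with no relation between the waves except that their speeds are distinct. This removes the relative speed condition that has accompanied the energy method since the work of Martel, Merle and Tsai. We cover an explicit range of waves for every $0<\sigma<1$ and, with finitely many exceptions, a range of waves for $1<\sigma\le1.85$. Both ranges exhaust the family of solitary waves as $\sigma\to1$. The same proof applies to the pure power and cubic--quintic Schr\"odinger equations. The main point is that a solitary wave, even one with an internal mode, cannot lose an appreciable amount of mass to the radiation.
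\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with solutions close to a sum of solitary waves for the generalized derivative Schr\"odinger equation (gDNLS)
\begin{equation}\label{gdnls}
iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\qquad u(0)=u_0\in H^1(\R),\qquad \sigma>0 .
\end{equation}
The equation is $L^2$-subcritical for $\sigma<1$ and $L^2$-supercritical for $\sigma>1$. For $\sigma=1$ it is completely integrable. We treat it as a member of the class
\begin{equation}\label{eq}
iu_t+u_{xx}+\cN(u)=0,\qquad \cN(u)=ig(|u|^2)u_x+f(|u|^2)u,
\end{equation}
where $g(\rho)$ and $f(\rho)$ are finite real linear combinations of positive powers of $\rho$, and $\sigma$ denotes the smallest exponent that occurs. Let $G,F$ be the primitives of $g,f$ that vanish at $0$, and let $s(\rho)=G(\rho)/(2\rho)$. The mass, momentum and energy are
\begin{gather*}
M(u)=\frac12\int|u|^2,\qquad P(u)=-\frac12\Im\int\bar uu_x,\\
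E(u)=\frac12\int|u_x|^2+\int s(|u|^2)\Im(\bar uu_x)-\frac12\int F(|u|^2).
\end{gather*}
The Cauchy theory for \eqref{gdnls} is due to Hayashi and Ozawa.

\begin{theorem}[\cite{HO}]\label{thm:HO}
If $\sigma\ge1$, then \eqref{gdnls} is locally well-posed in $H^1$, with a lifespan bounded below in terms of $\|u_0\|_{H^1}$, and $M$, $E$ are conserved. If $0<\sigma<1$, then for every $u_0\in H^1$ there is a solution in $(C_w\cap L^\infty)(\R,H^1)$ such that $M(u(t))=M(u_0)$ and $E(u(t))\le E(u_0)$ for all $t$.
\end{theorem}

Pineau and Taylor \cite{PT} proved well-posedness in $H^1$ for $\sqrt3/2<\sigma<1$. We shall not need uniqueness. By a \emph{solution} we mean any distributional solution $u\in C([0,T^*),L^2)\cap L^\infty_{loc}([0,T^*),H^1)$ with $E(u(t))\le E(u_0)$ for all $t$.

Let $p=(\omega,c)$ with $\kappa^2:=\omega-c^2/4>0$. Suppose that
\[
\Pi(\rho)=\kappa^2+cs(\rho)-s(\rho)^2-F(\rho)/\rho
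\]
has a first positive zero and that this zero is simple. Let $\Phi$ be the positive, even, decaying solution of $(\Phi')^2=\Phi^2\Pi(\Phi^2)$. Then \eqref{eq} has the solitary wave $e^{i\omega t}Q_p(x-ct)$, where
\[
Q_p=\Phi e^{i\Theta},\qquad \Theta(y)=\frac c2y-\int_0^ys(\Phi^2).
\]
For \eqref{gdnls} every $p$ with $4\omega>c^2$ is allowed, and
\[
\Phi^{2\sigma}(y)=\frac{(\sigma+1)(4\omega-c^2)}{2\sqrt\omega\,(\cosh(2\sigma\kappa y)-z)},\qquad z:=\frac{c}{2\sqrt\omega}\in(-1,1).
\]
Up to scaling, the wave depends only on $z$. The orbital stability of a single wave was studied by Colin and Ohta \cite{CO} for $\sigma=1$, and by Liu, Simpson and Sulem \cite{LSS} for general $\sigma$.

The $H^1$ stability of sums of solitary waves was first proved by Martel, Merle and Tsai \cite{MMT}, for certain equations with $g=0$ and for large enough relative speeds. Their method was adapted to \eqref{gdnls} with $\sigma=1$ by Miao, Tang and Xu \cite{MTX} and by Le Coz and Wu \cite{LW}. Tang and Xu \cite{TX} treated two waves for $1<\sigma<2$. The method uses a quantity that is monotone across a line of slope $2(\omega_2-\omega_1)/(c_2-c_1)$, and this line must pass between the waves. It therefore requires at least
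\begin{equation}\label{speed}
c_1<2\,\frac{\omega_2-\omega_1}{c_2-c_1}<c_2,\qquad\text{that is,}\qquad 4|\kappa_2^2-\kappa_1^2|<(c_2-c_1)^2 .
\end{equation}
Waves of different widths that separate slowly are excluded.

Other approaches use either complete integrability, as in \cite{KT}, or dispersive estimates for charge transfer Hamiltonians. For the latter see Perelman \cite{Pe1,Pe2}, Rodnianski, Schlag and Soffer \cite{RSS}, and Chen and Moutinho \cite{ChM1,ChM2}. The dispersive approach concerns spatially localized perturbations and semilinear terms that are sufficiently flat at the origin. For \eqref{gdnls} with $\sigma<2$ there are solitary waves of arbitrarily small $H^1$ norm, so a small $H^1$ perturbation need not disperse at all.

Our aim is to remove \eqref{speed}. We use the following terminology.

\begin{definition}\label{def:stable}
Let $p_k^0=(\omega_k^0,c_k^0)$, $1\le k\le N$, with $c_1^0<\dots<c_N^0$. The sum of the waves $Q_{p_k^0}$ is \emph{orbitally and asymptotically stable} if there are $C,\theta_0,\delta_0,L_0>0$ with the following property. Let $0<\delta<\delta_0$ and $L>L_0$, and let $u$ be a solution with
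\[
\Big\|u_0-\sum_ke^{i\gamma_k^0}Q_{p_k^0}(\cdot-x_k^0)\Big\|_{H^1}\le\delta,\qquad x_{k+1}^0-x_k^0\ge L .
\]
Then there are functions $x_k(t),\gamma_k(t)$ such that
\begin{equation}\label{orb}
\sup_{0\le t<T^*}\Big\|u(t)-\sum_ke^{i\gamma_k(t)}Q_{p_k^0}(\cdot-x_k(t))\Big\|_{H^1}\le C(\delta+e^{-\theta_0L}).
\end{equation}
Moreover, if $T^*=\infty$, there are $p_k^+=(\omega_k^+,c_k^+)$ with $|p_k^+-p_k^0|\le C(\delta+e^{-\theta_0L})$ such that, as $t\to\infty$, we have $x_k(t)/t\to c_k^+$ and
\begin{equation}\label{asy}
e^{-i\gamma_k(t)}u(t,\cdot+x_k(t))\to Q_{p_k^+}\quad\text{weakly in $H^1$ and locally uniformly.}
\end{equation}
\end{definition}

By \eqref{orb}, the maximal solutions given by Theorem \ref{thm:HO} are then global. Here is our main result.

\begin{theorem}\label{thm:gdnls}
Consider \eqref{gdnls}. Let $N\ge1$, $c_1^0<\dots<c_N^0$ and $z_k=c_k^0/(2\sqrt{\omega_k^0})\in(-1,1)$. The sum of the waves $Q_{p_k^0}$ is orbitally and asymptotically stable in each of the following cases.
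\begin{enumerate}
\item[(a)] $0<\sigma<1$, and $z_k\ge1-\dfrac{4\sigma^2}{1+\sigma}$ for all $k$.
\item[(b)] $\sigma\in(1,1.85]\setminus\Sigma$, and $z_k\in(-1,z_*(\sigma)]\setminus\mathcal Z_\sigma$ for all $k$.
\end{enumerate}
Here $\Sigma$ is a fixed finite set, $\mathcal Z_\sigma$ is a finite set depending only on $\sigma$, and $z_*(\sigma)>-1$. Moreover $z_*(\sigma)\ge0$ for $\sigma\le5/4$, and $z_*(\sigma)\to1$ as $\sigma\downarrow1$.
\end{theorem}

The proof also gives the corresponding result for the usual Schr\"odinger equation.

\begin{theorem}\label{thm:nls}
Sums of solitary waves with $c_1^0<\dots<c_N^0$ are orbitally and asymptotically stable
\begin{enumerate}
\item[(a)] for $iu_t+u_{xx}+|u|^{2\sigma}u=0$ with $\sigma\in(1,1.85]\setminus\Sigma$, without any condition on the waves;
\item[(b)] for $iu_t+u_{xx}+|u|^2u-|u|^4u=0$, if each wave has $\kappa^2\le9/50$. (These waves exist for $\kappa^2<3/16$.)
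\end{enumerate}
\end{theorem}

Both theorems follow from a criterion that involves one wave at a time. Roughly speaking, a wave is \emph{admissible} if it satisfies the usual stability condition, has no embedded eigenvalue or threshold resonance, and has either no internal mode or a single one obeying the Fermi golden rule. The precise statement is Definition \ref{def:adm}.

\begin{theorem}\label{thm:gen}
For \eqref{eq}, every sum of admissible solitary waves with $c_1^0<\dots<c_N^0$ is orbitally and asymptotically stable.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item \emph{The relative speeds.} When \eqref{speed} fails, a transfer of mass from one wave to the other can release energy, and the conservation laws and monotonicity formulas do not forbid it. We show that this transfer does not take place (Proposition \ref{prop:mass}). After a Fourier transform in time, the exchange of mass between a wave and the radiation is an even function of the frequency. It is small at negative frequencies, where nothing propagates, and hence it is small at all frequencies. An internal mode adds a term of favorable sign. We may then use monotonicity across curves that travel with the waves themselves.

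\item \emph{Tools from earlier work.} The final energy argument follows the scheme of \cite{MMT,MTX,TX}. The treatment of the nonlinear term in the virial estimate is due to Kowalczyk, Martel and Mu\~noz \cite{KMM}. The profile with an internal mode, and the idea of combining one virial estimate with a linear estimate, come from the work of Cuccagna and Maeda \cite{CM1} on a single wave. For $g=0$, the transformation in Section \ref{sec:spec} is that of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}, Martel \cite{Ma} and Rialland \cite{Ri}. Its extension to \eqref{gdnls} appears to be new. Theorems \ref{thm:gdnls}(b) and \ref{thm:nls}(a) use one computation from \cite{CM1,CM2}, stated as Theorem \ref{thm:CM}. No numerical input is used.

\item \emph{What is not covered.} Theorem \ref{thm:gdnls} does not include every orbitally stable wave. In particular, we do not treat internal modes whose second harmonic lies below the continuous spectrum. We do not know whether $\Sigma$ and $\mathcal Z_\sigma$ can be taken empty.
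\end{enumerate}
\end{remark}

The paper is organized as follows. Section \ref{sec:pre} describes the linearized operator and defines admissible waves. Section \ref{sec:mod} contains the modulation analysis. In Section \ref{sec:mon} we prove the monotonicity formula, a local decay estimate, and the estimate on the mass of each wave. Theorem \ref{thm:gen} is proved in Section \ref{sec:proof}, and Theorems \ref{thm:gdnls} and \ref{thm:nls} in Section \ref{sec:spec}. Appendix A verifies the stability condition. Appendix B contains the expansions of the nonlinearity and of the energy.

\section{Preliminary results}\label{sec:pre}

Let $(u,v)=\Re\int u\bar v$. Equation \eqref{eq} reads $iu_t=E'(u)$, where $E'(u)=-u_{xx}-\cN(u)$. Also $M'(u)=u$ and $P'(u)=iu_x$. Put $S_p=E+\omega M+cP$. For $\phi>0$ and real $\vartheta$,
\begin{equation}\label{polar}
2S_p(\phi e^{i\vartheta})=\int\phi_y^2+\phi^2\Pi(\phi^2)+\phi^2\Big(\vartheta_y-\frac c2+s(\phi^2)\Big)^2 .
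\end{equation}
Hence $S_p'(Q_p)=0$, and $d(p):=S_p(Q_p)$ satisfies $d'(p)=(M(Q_p),P(Q_p))$. The function $Q=Q_p$ is smooth in $(y,p)$, and $\Phi\approx e^{-\kappa|y|}$. The $y$-derivatives of $Q$ are $O(\Phi)$, and each $p$-derivative costs at most a factor $1+|y|$.

Let $L_p=S_p''(Q_p)=-\partial_y^2+ic\partial_y+\omega-\cN'(Q)$. Differentiating $S_p'(Q_p)=0$ gives
\begin{equation}\label{kernel}
L_p(iQ)=L_pQ'=0,\qquad L_p\partial_\omega Q=-Q,\qquad L_p\partial_cQ=-iQ' .
\end{equation}
Set
\[
\ell=\Phi'/\Phi,\qquad D_\pm=\partial_y\pm\ell,\qquad \kk=2\Phi^2s'(\Phi^2),\qquad L_+=-\partial_y^2+\Phi'''/\Phi' .
\]
For $\eta=e^{i\Theta}(\eta_1+i\eta_2)$ with $\eta_1,\eta_2$ real, the second variation of \eqref{polar} is
\begin{equation}\label{form}
(L_p\eta,\eta)=(L_+\eta_1,\eta_1)+\|\varpi\|_{L^2}^2,\qquad \varpi=D_-\eta_2+\kk\eta_1 .
\end{equation}
The next fact is standard \cite{GSS,LSS,TX}. We recall its short proof.

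\begin{proposition}[Coercivity]\label{prop:coer}
Assume $\det d''(p)<0$. Then the form $(i\cdot,\cdot)$ is nondegenerate on the real span of $iQ,Q',\partial_\omega Q,\partial_cQ$. If $(i\eta,T)=0$ for all $T$ in this span, then $(L_p\eta,\eta)\gtrsim\|\eta\|_{H^1}^2$.
\end{proposition}

\begin{proof}
The form $(i\cdot,\cdot)$ vanishes on the span of $iQ,Q'$. Up to signs, it pairs this span with $\partial_\omega Q,\partial_cQ$ through the matrix $d''(p)$. This gives the first claim.

Since $L_+\Phi'=0$ and $\Phi'$ has one zero, $L_+$ has exactly one negative eigenvalue. By \eqref{form}, $L_p$ has at most one negative direction. If $L_p\eta=0$, then $D_+\varpi=0$, so $\varpi=0$ and $L_+\eta_1=0$. Thus $\ker L_p$ is spanned by $iQ,Q'$.

As $d''$ has a positive direction, \eqref{kernel} provides a combination $U$ of $\partial_\omega Q,\partial_cQ$ with $(L_pU,U)<0$. On the hyperplane $(L_pU,\eta)=0$ the form of $L_p$ is therefore nonnegative, and it vanishes only on $\ker L_p$. The orthogonality conditions place $\eta$ in this hyperplane and exclude the kernel. Coercivity follows by weak compactness, since the coefficients of $\cN'(Q)$ decay and $\kappa>0$.
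\end{proof}

Define $\mathsf L$, $\cV$ and $\cW$ by
\[
\mathsf Lv=e^{-icy/2}L_p(e^{icy/2}v)=-v''+\kappa^2v-\cV v-\cW\bar v .
\]
Here $\cW$ is a function and $\cV$ is a complex linear, symmetric, first order operator. Their coefficients decay exponentially, together with all derivatives. The linearized equation $iv_t=\mathsf Lv$ has the solution $e^{-i\tau t}V_1+e^{i\tau t}\overline{V_2}$ when $V=(V_1,V_2)$ solves
\begin{equation}\label{mode}
\cL V=\tau\J V,\qquad
\cL=\begin{pmatrix}-\partial_y^2+\kappa^2-\cV&-\cW\\-\overline\cW&-\partial_y^2+\kappa^2-\overline\cV\end{pmatrix},\quad
\J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
A \emph{mode of frequency} $\tau\in\R$ is a nonzero solution of \eqref{mode} with $V'\in L^2$. The map $(V_1,V_2)\mapsto(\overline{V_2},\overline{V_1})$ exchanges the frequencies $\pm\tau$.

By the asymptotic theory of linear ordinary differential equations, \eqref{mode} has, near each end of $\R$, a basis of solutions asymptotic to those of the constant coefficient system. So a mode is bounded and all its derivatives decay exponentially. The mode itself decays exponentially unless $|\tau|=\kappa^2$. Thus the modes are the eigenfunctions and the threshold resonances.

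\begin{definition}\label{def:adm}
The wave $Q_p$ is \emph{admissible} if $\det d''(p)<0$ and one of the following holds.
\begin{enumerate}
\item[(A0)] There is no mode of positive frequency.
\item[(A1)] $\sigma>1$. Up to scalar multiples there is exactly one mode $V$ of positive frequency, and its frequency $\lambda$ lies in $(\kappa^2/2,\kappa^2)$. For $b\in\C$ put $\xi(b)=e^{icy/2}(bV_1+\overline{bV_2})$ and write
\[
e^{-icy/2}\cN''(Q)(\xi(b),\xi(b))=b^2\widetilde K_1+|b|^2\widetilde K_0+\overline{b^2\widetilde K_2}.
\]
Then the following Fermi golden rule holds:
\begin{equation}\label{FGR}
(\cL-2\lambda\J)U=(\widetilde K_1,\widetilde K_2)\quad\text{has no solution with }U'\in L^2 .
\end{equation}
\end{enumerate}
\end{definition}

We treat the two cases together. In case (A0), all terms that contain $b$ are absent.

In case (A1) we have $L_p\xi(b)=i\xi(-i\lambda b)$. Pairing this with the four functions in \eqref{kernel}, in the order listed, shows that $\xi(b)$ satisfies the orthogonality conditions of Proposition \ref{prop:coer}. Hence
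\begin{equation}\label{xipos}
(i\xi(-i\lambda b),\xi(b))=(L_p\xi(b),\xi(b))\approx|b|^2 .
\end{equation}
So $\lambda$ is an isolated, algebraically simple eigenvalue of $\J\cL$. It continues to smooth families $\lambda(p)$, $\xi_p$ for nearby $p$, and $\xi_p$ and its derivatives decay exponentially.

Let $\cT$ be $e^{-icy/2}$ times the real span of $iQ,Q',\partial_\omega Q,\partial_cQ,\xi(1),\xi(i)$. Let $\cT_\C$ be the complex span of the pairs $(T,\overline T)$, $T\in\cT$. We denote by $\langle\cdot,\cdot\rangle$ the Hermitian product of $L^2(\R,\C^2)$. We have shown the following.

\begin{lemma}\label{lem:T}
Let $Q_p$ be admissible. Then every mode belongs to $\cT_\C$, and $\langle\J\cdot,\cdot\rangle$ is nondegenerate on $\cT_\C$. The operator $\J\cL$ preserves $\cT_\C$, and its eigenvalues there belong to $\{0,\pm\lambda\}$.
\end{lemma}

Finally we record the local conservation laws.

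\begin{lemma}\label{lem:laws}
Let $w\in C_tL^2\cap L^\infty_tH^1$ solve $iw_t+w_{xx}+\cN(w)=\cE\in L^\infty_tL^2$, and let $\chi\in C_b^3(\R)$ be real. Then, with $g,G,f,F$ evaluated at $|w|^2$,
\begin{align*}
\frac d{dt}\int\chi|w|^2&=\int\chi'\big(2\Im(\bar ww_x)+G\big)+2\Im\int\chi\bar w\cE,\\
\frac d{dt}\int\chi\Im(\bar ww_x)&=\int\chi'\big(2|w_x|^2+g\Im(\bar ww_x)+F-|w|^2f\big)-\frac12\int\chi'''|w|^2\\
&\quad+\Re\int\cE\,(2\chi\bar w_x+\chi'\bar w).
\end{align*}
In particular, every solution of \eqref{eq} conserves $M$ and $P$.
\end{lemma}

\begin{proof}
Regard $\cE-\cN(w)\in L_t^\infty L^2$ as a source term in the free equation. Mollify in $x$, compute, and pass to the limit. Then apply the chain rule in $H^1$ to the terms containing $\cN(w)$.
\end{proof}

\section{Modulation analysis}\label{sec:mod}

In Sections \ref{sec:mod}--\ref{sec:proof} the waves $Q_{p_k^0}$ are admissible. Put $\sigma'=\min(1,2\sigma)$. We fix $a\in(0,1/4)$ much smaller than the decay rates of $\Phi^{\sigma'}$ and of the internal modes of these waves.

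\subsection{The profile of one wave}
Let $p^0$ be one of the $p_k^0$. For $q=(p,b,\gamma,x_*)$ with $(p,b)$ near $(p^0,0)$, put
\[
R(q)=e^{i\gamma}\big(Q_p+\xi_p(b)\big)(y),\qquad y=x-x_* .
\]
We write $\partial_j$ for the derivatives in the real coordinates of $q$. The antisymmetric matrix $\Omega_{jl}=(i\partial_jR,\partial_lR)$ is invertible. So there are unique $\Gamma_j(q)\in\R$ and $r(q)$ such that
\begin{equation}\label{defr}
E'(R)=i\sum_j\Gamma_j\partial_jR+r,\qquad (r,\partial_lR)=0\quad\text{for all }l .
\end{equation}
The vector $\Gamma$ does not depend on $\gamma$ or $x_*$. Hence $\partial_\gamma r=ir$ and $\partial_{x_*}r=-r_x$. From now on $\mathsf L$, $\cL$, $\cT$, $\kappa$ and $\lambda$ refer to $p^0$.

\begin{lemma}\label{lem:profile}
We have $\Gamma=(0,-i\lambda(p)b,\omega,c)+O(|b|^2)$ and
\[
|r|\lesssim|b|^2e^{-4a|y|},\qquad |\partial_pr|+|\partial_br|\lesssim|b|e^{-4a|y|}.
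\]
There is a quadratic expression $K(b)=b^2K_1+|b|^2K_0+\overline{b^2K_2}$ such that, as $(p,b)\to(p^0,0)$,
\[
e^{-i\gamma-ic^0y/2}\,\partial_b^jr=\partial_b^jK(b)+o(|b|^{2-j})e^{-2a|y|},\qquad j=0,1 .
\]
In case (A1), \eqref{FGR} remains true with $(K_1,K_2)$ in place of $(\widetilde K_1,\widetilde K_2)$.
\end{lemma}

\begin{proof}
In case (A0), $r=0$. In case (A1), the equations for $Q_p$ and $\xi_p$ show that the first identity in \eqref{defr} holds with $\Gamma$ replaced by $(0,-i\lambda(p)b,\omega,c)$ and $r$ replaced by
\[
-e^{i\gamma}\big[\cN(Q_p+\xi_p)-\cN(Q_p)-\cN'(Q_p)\xi_p\big].
\]
Since $\sigma>1$, the maps $u\mapsto g(|u|^2)$ and $u\mapsto f(|u|^2)u$ are $C^2$ on $\C$. So the bracket is $O(|b|^2)$, and imposing the orthogonality changes $\Gamma$ by $O(|b|^2)$. Moreover $\Gamma$ and $r$ are $C^2$ in $(p,b)$, with exponential bounds in $y$. The estimates follow from Taylor's formula.

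By construction, $(K_1,K_2)+\frac12(\widetilde K_1,\widetilde K_2)\in\J\cT_\C$. By Lemma \ref{lem:T}, $\cL-2\lambda\J$ maps $\cT_\C$ onto $\J\cT_\C$. This proves the last claim.
\end{proof}

Write
\[
\mathcal D(w)=\cN(R+w)-\cN(R)-\cN(w),\qquad \cN_2(w)=\cN(R+w)-\cN(R)-\cN'(R)w .
\]
The following pointwise bounds are proved in Appendix B.

\begin{lemma}\label{lem:pointwise}
Let $|w|\lesssim1$. Then $\mathcal D(w)=i\varrho\,w_x+O(e^{-4a|y|}|w|)$, where $\varrho$ is real and $|\varrho|\lesssim e^{-4a|y|}$. Furthermore
\[
|\cN_2(w)|+|\cN(w)|\lesssim|w|^{\sigma'}(|w|+|w_x|),\qquad
|\cN_2(w)||\partial_jR|\lesssim e^{-4a|y|}|w|(|w|+|w_x|).
\]
\end{lemma}

Since $d''(p^0)$ is invertible, we can define $p^*=(\omega^*,c^*)$ near $p^0$, and the energy $\fe$ stored in the internal mode, by
\[
d'(p^*)=(M(R),P(R)),\qquad \fe=E(R)-E(Q_{p^*})=S_{p^*}(R)-d(p^*).
\]
Because $(\xi_p,Q_p)=(\xi_p,iQ_p')=0$, and by \eqref{xipos},
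\begin{equation}\label{estar}
|p^*-p|\lesssim|b|^2,\qquad \fe\approx|b|^2 .
\end{equation}

\subsection{Decomposition of the solution}
Let $u$ be as in Definition \ref{def:stable}. We look for $q_k(t)=(p_k,b_k,\gamma_k,x_k)$ such that, with
\[
R_k=R(q_k),\qquad w_k=u-R_k,\qquad \eps=u-\sum_kR_k,
\]
we have
\begin{equation}\label{orth}
(iw_k,\partial_jR_k)=0\quad\text{for all }j,k .
\end{equation}
Note that $w_k$ contains the other waves, and that the conditions for different $k$ are decoupled. As $\Omega$ is invertible, the implicit function theorem gives $q_k(0)$ with
\begin{equation}\label{init}
\|\eps(0)\|_{H^1}+|p_k(0)-p_k^0|+|b_k(0)|+|x_k(0)-x_k^0|\lesssim\delta+e^{-aL}.
\end{equation}
It also continues the $q_k$ as Lipschitz functions of $t$ as long as
\begin{equation}\label{boot}
\|\eps\|_{L^2}+\|\eps\|_{L^\infty}+\sum_k\big(|p_k-p_k^0|+|b_k|\big)\le\alpha,\qquad x_{k+1}-x_k\ge L/2,
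\end{equation}
where $\alpha$ is small. The quantities in \eqref{boot} are continuous in $t$. \emph{Until the end of Section \ref{sec:proof} we work on an interval $[0,T]$, $T<T^*$, on which \eqref{boot} holds.}

We shall choose three large constants $B,T_0,A$ in this order, then $\alpha$, and finally $\delta_0$ and $L_0$. Implicit constants depend on none of these, nor on $u$ or $T$, unless a subscript says so. We write $o(1)$ for a quantity that tends to $0$ as $\alpha+\delta+L^{-1}\to0$, for fixed $B,T_0,A$, uniformly in $u$ and $T$. The energy inequality and \eqref{boot} imply (see Appendix B)
\begin{equation}\label{H1small}
\|\eps\|_{H^1}=o(1).
\end{equation}

Now fix $k$. We drop this index except on $x_k$, and put $y=x-x_k(t)$ and $m=\dot q-\Gamma(q)$. By \eqref{defr},
\begin{equation}\label{eqw}
iw_t+w_{xx}+\cN(w)=\cE:=-\mathcal D(w)+r-i\sum_jm_j\partial_jR .
\end{equation}
We measure the perturbation near the wave by
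\[
n^2=\int e^{-a|y|}|w|^2+|b|^4,\qquad n_1^2=n^2+\int e^{-a|y|}|w_x|^2 .
\]
Both quantities are $o(1)$.

\begin{lemma}\label{lem:param}
We have $|m|\le o(1)n$, $|\dot x_k-c^*|\lesssim n$, $|\dot p^*|\lesssim n_1^2$, and
\begin{gather}
\sum_l\Omega_{lj}m_l=(\partial_jr,w)+O(nn_1),\label{modeq}\\
\cE=-i\varrho\,w_x+O\big(e^{-4a|y|}(|w|+n)\big).\label{Ebound}
\end{gather}
\end{lemma}

\begin{proof}
We differentiate \eqref{orth} in time and insert
\[
iw_t=E''(R)w-\cN_2(w)+r-i\sum_lm_l\partial_lR .
\]
Applying $\partial_j$ to \eqref{defr} and using \eqref{orth}, we find
\[
(E''(R)w,\partial_jR)=(w,\partial_jr)+\sum_l\Gamma_l(w,i\partial_j\partial_lR).
\]
The result is
\[
\sum_lm_l\big[\Omega_{lj}+(w,i\partial_j\partial_lR)\big]=(\partial_jr,w)-(\cN_2(w),\partial_jR).
\]
The last term is $O(nn_1)$ by Lemma \ref{lem:pointwise}. By Lemma \ref{lem:profile}, with an integration by parts for $\partial_{x_*}r$,
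\[
|(\partial_jr,w)|\lesssim|b|n+|b|^2n_1\le o(1)n .
\]
This gives the bound on $m$ and \eqref{modeq}. Then \eqref{Ebound} and the bound on $\dot x_k-c^*$ follow from Lemmas \ref{lem:profile}, \ref{lem:pointwise} and \eqref{estar}.

By \eqref{orth}, $M(u)=M(R)+M(w)$ and $P(u)=P(R)+P(w)$. Lemma \ref{lem:laws} with $\chi=1$ yields
\begin{equation}\label{dM}
\frac d{dt}M(R)=-\Im\int\bar w\cE,\qquad \frac d{dt}P(R)=\Re\int\cE\bar w_x .
\end{equation}
Both are $O(n_1^2)$, and hence so is $\dot p^*$.
\end{proof}

In particular $\dot x_k=c_k^0+o(1)$, so for some $c_*>0$
\begin{equation}\label{gap}
x_{k+1}(t)-x_k(t)\ge L-1+c_*t .
\end{equation}
We choose $\theta=\theta(A)\in(0,a)$ so small that $e^{-(x_{k+1}-x_k)/A}\lesssim e^{-2\theta(L+t)}$. We write $\negl$ for any term bounded by $C_Ae^{-2\theta(L+t)}$. The overlaps of different waves are of this kind. With $\Delta h=h(t)-h(0)$, put
\begin{gather*}
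\mathcal X(t)=\|\eps(t)\|_{H^1}^2+\sum_k\big(|b_k(t)|^2+|\Delta M(R_k)|+|\Delta P(R_k)|\big),\\
X_0=\delta^2+e^{-\theta L},\qquad X=X_0+\sup_{[0,T]}\mathcal X .
\end{gather*}
Then $X=o(1)$, $\mathcal X(0)\lesssim X_0$ and $n_1^2\lesssim X$. A term $\negl$ and its time integral are both $o(1)X$. Our goal is to prove $X\lesssim X_0$.

We next freeze the coefficients at $p^0$. Let
\[
v(t,y)=e^{-i\gamma-ic^0y/2}w(t,x_k+y),\qquad \psi(y)=e^{-|y|/B},\qquad K^\sharp(b)=b^2K_1-\overline{b^2K_2}.
\]
We always assume $10/a\le B\le A/4$.

\begin{lemma}\label{lem:frozen}
We have $iv_t=\mathsf Lv+K(b)+\cF$, where
\begin{equation}\label{Fbound}
\int\psi|\cF|^2\le o(1)\Big(n^2+\int\psi(|v|^2+|v_y|^2)\Big)+\negl .
\end{equation}
For $T'$ in a fixed basis of $\cT$,
\begin{equation}\label{small}
|(iv,T')|+\Big|\frac d{dt}b^2+2i\lambda b^2\Big|+\Big|\frac d{dt}|b|^2\Big|\le o(1)n .
\end{equation}
Finally,
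\begin{align}
\frac d{dt}M(R)&=-\Im\int\bar v\,\big(K(b)-\cW\bar v\big)+o(1)n_1^2,\label{dM2}\\
\frac d{dt}\fe&=-2\lambda\Im\int\bar v\,K^\sharp(b)+o(1)n_1^2.\label{de}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eqw}, the function $\eta=e^{ic^0y/2}v$ satisfies
\begin{align*}
i\eta_t={}&L_{p^0}\eta+(\dot\gamma-\omega^0)\eta+i(\dot x_k-c^0)\eta_y-\big[\cN'(Q_p+\xi_p(b))-\cN'(Q_{p^0})\big]\eta\\
&+e^{-i\gamma}\Big(r-\cN_2(w)-i\sum_jm_j\partial_jR\Big).
\end{align*}
The linear terms after $L_{p^0}\eta$ have coefficients $o(1)$. Up to the midpoints between $x_k$ and its neighbours we have $|w|=o(1)$, so there $|\cN_2(w)|\le o(1)(|w|+|w_x|)$. Beyond the midpoints $\psi=\negl$. With Lemmas \ref{lem:profile} and \ref{lem:param} this proves \eqref{Fbound}. The bound \eqref{small} follows from \eqref{orth} and from $\dot b=-i\lambda(p)b+O(n)$.

By Lemma \ref{lem:pointwise}, the function $\mathcal D(w)-\cN'(R)w=\cN_2(w)-\cN(w)$ is bounded by
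\[
C\min\big(e^{-4a|y|},|w|^{\sigma'}\big)(|w|+|w_x|)\le o(1)e^{-a|y|}(|w|+|w_x|).
\]
So \eqref{dM} gives $\frac d{dt}M(R)=-\Im\int\bar v(K-\cV v-\cW\bar v)+o(1)n_1^2$. As $\cV$ is symmetric, this is \eqref{dM2}.

For \eqref{de}, let $\widetilde\Gamma=\Gamma-(0,0,\omega^*,c^*)=(0,-i\lambda(p)b,0,0)+O(|b|^2)$. Since $M'(R)=-i\partial_\gamma R$ and $P'(R)=-i\partial_{x_*}R$, the definition of $p^*$ and \eqref{defr} give
\[
\dot\fe=(S_{p^*}'(R),\partial_tR)=\sum_{j,l}\widetilde\Gamma_j\Omega_{jl}(\Gamma_l+m_l).
\]
The terms with $\Gamma_l$ sum to zero, because $\Omega$ is antisymmetric and $E$ is invariant under phase rotation and translation. By \eqref{modeq} and Lemma \ref{lem:profile},
\[
\dot\fe=-\sum_j\widetilde\Gamma_j(\partial_jr,w)+O(|b|nn_1)=-\big(\partial_bK(b)[-i\lambda b],v\big)+o(1)n_1^2 .
\]
Since $\partial_bK(b)[-i\lambda b]=-2i\lambda K^\sharp(b)$, this is \eqref{de}.
\end{proof}

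\section{Monotonicity formula}\label{sec:mon}

We continue to work near the $k$-th wave.

\subsection{Monotonicity across a curve that travels with the wave}
Let
\[
\zeta(y)=\frac{e^{-y/A}}{1+e^{-y}},\qquad A'=\int\zeta^2\approx A,\qquad \chi(y)=\frac1{A'}\int_{-\infty}^y\zeta^2 .
\]
Thus $\chi$ increases from $0$ to $1$ over a distance $A$ to the right of the wave, and it is $O(1/A)$ near the wave. Uniformly in $A\ge10/a$,
\begin{equation}\label{zeta}
\zeta\le1,\quad |\zeta'|\lesssim\zeta,\quad |(\log\zeta)''|\le e^{-|y|},\quad A'(\chi+\chi')\lesssim e^{a|y|}\zeta^2 .
\end{equation}
Define $h_\pm=\zeta(\pm y)e^{-ic^*y/2}w$ and
\[
\cJ^\pm=\int\chi(\pm y)\Im(\bar ww_x)-\frac{c^*}2\Big(\int\chi(\pm y)|w|^2-2\sum_{\pm(l-k)>0}M(R_l(0))\Big).
\]
Since $w=\eps+\sum_{l\ne k}R_l$, the conditions \eqref{orth} for the other waves give
\begin{equation}\label{split}
\begin{aligned}
\int\chi(\pm y)|w|^2&=2\sum_{\pm(l-k)>0}M(R_l)+\int\chi(\pm y)|\eps|^2+\negl,\\
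\int\chi(\pm y)\Im(\bar ww_x)&=-2\sum_{\pm(l-k)>0}P(R_l)+\int\chi(\pm y)\Im(\bar\eps\eps_x)+\negl .
\end{aligned}
\end{equation}
Hence the bracket in the definition of $\cJ^\pm$ is $O(X)$, and $|\Delta\cJ^\pm|\lesssim X$.

\begin{proposition}\label{prop:virial}
With $C$ independent of $A$,
\[
\pm A'\frac d{dt}\cJ^\pm\ge\|\partial_yh_\pm\|_{L^2}^2-Cn^2-o(1)n_1^2-\negl .
\]
\end{proposition}

\begin{proof}
The two signs are treated in the same way, so we take $+$. Write $h=h_+=\zeta\tilde w$. By Lemma \ref{lem:laws} and \eqref{eqw}, taking the motion of the weight into account,
\[
A'\frac d{dt}\cJ^+=I_1+I_2+I_3+I_4+O(A|\dot c^*|X),
\]
where
\begin{align*}
I_1&=\int2\zeta^2|\tilde w_y|^2-\frac12(\zeta^2)''|w|^2,\qquad\qquad
I_2=-(\dot x_k-c^*)\Im\int\bar hh_y,\\
I_3&=\int\zeta^2\Big(g\Im(\bar ww_x)+F-|w|^2f-\frac{c^*}2G\Big),\\
I_4&=A'\Re\int\cE(2\chi\bar w_x+\chi'\bar w)-A'c^*\Im\int\chi\bar w\cE .
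\end{align*}
By Lemma \ref{lem:param}, $A|\dot c^*|X\le o(1)n_1^2$. In this proof $\|\cdot\|$ is the $L^2$ norm.

\emph{Estimates for $I_1$ and $I_2$.} An integration by parts and \eqref{zeta} give
\[
I_1=2\|h_y\|^2+\int(\log\zeta)''|h|^2\ge2\|h_y\|^2-n^2 .
\]
Since $\|h\|\lesssim1$, Lemma \ref{lem:param} gives $|I_2|\lesssim n\|h_y\|$.

\emph{Estimate for $I_4$.} We insert \eqref{Ebound}. The term quadratic in $w_x$ vanishes because $\varrho$ is real. By \eqref{zeta} and $\zeta|w_x|\lesssim|h_y|+|h|$,
\[
|I_4|\lesssim\int\zeta^2e^{-3a|y|}(|w|+n)(|w|+|w_x|)\lesssim n^2+n\|h_y\| .
\]

\emph{Estimate for $I_3$.} Since $w$ is bounded and $\zeta^2\Im(\bar ww_x)=\Im(\bar hh_y)+\frac{c^*}2|h|^2$,
\[
|I_3|\le\frac14\|h_y\|^2+C\int|w|^{2\sigma}|h|^2 .
\]
Let $D=(x_{k+1}-x_k)/2$, with $D=\infty$ if $k=N$. In the last integral, the region $y<0$ contributes $O(n^2)$ and the region $y>D$ contributes $\negl$. On $(0,D)$ we have $|w|=o(1)$ and $\zeta\approx e^{-y/A}$. The contribution of this interval is comparable to $I_0=\int_0^De^{2\sigma y/A}|h|^{2+2\sigma}$. As in \cite{KMM}, we integrate by parts. The boundary term at $0$ is nonpositive, so
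\[
I_0\lesssim A\int_0^De^{2\sigma y/A}|h|^{1+2\sigma}|h_y|+\negl\lesssim A\|w\|_{L^\infty(0,D)}^\sigma I_0^{1/2}\|h_y\|+\negl .
\]
Thus $I_0\le o(1)\|h_y\|^2+\negl$. Adding the four estimates completes the proof.
\end{proof}

\begin{corollary}\label{cor:weighted}
Let $\mathcal I=\int_0^Tn^2\,dt$. There is $C_1$ independent of $B$ such that
\[
\int_0^T\!\!\int\psi|v_y|^2\le C_1\mathcal I+C_BX,\qquad \int_0^T\!\!\int\psi|v|^2\le C_B(\mathcal I+X).
\]
\end{corollary}

\begin{proof}
We use Proposition \ref{prop:virial} with $4B$ in place of $A$. Put $H^2=\|\partial_yh_+\|_{L^2}^2+\|\partial_yh_-\|_{L^2}^2$. For $y>0$,
\[
|h_+(y)|\lesssim n+(1+\sqrt y)H,\qquad \psi\zeta^{-2}\lesssim e^{-y/(2B)},
\]
and $\zeta|v_y|\le|\partial_yh_+|+(B^{-1}+e^{-y}+o(1))|h_+|$. The same bounds hold with $h_-$ for $y<0$. Hence
\[
n_1^2+\int\psi|v_y|^2\lesssim H^2+n^2,\qquad \int\psi|v|^2\lesssim B^2(H^2+n^2).
\]
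Integrating Proposition \ref{prop:virial} in time and absorbing the term $o(1)n_1^2$, we get $\int_0^TH^2\lesssim\mathcal I+BX$.
\end{proof}

\subsection{Local decay}
The spectral hypotheses give the following estimate for ordinary differential equations. Put $\mathbf K_+=(K_1,K_2)$, $\mathbf K_0=(K_0,\overline{K_0})$ and $\mathbf K_-=(\overline{K_2},\overline{K_1})$, so that
\[
(K(b),\overline{K(b)})=b^2\mathbf K_++|b|^2\mathbf K_0+\bar b^2\mathbf K_- .
\]
Let $(\mathbf T_j)$ be a basis of $\cT_\C$.

\begin{lemma}\label{lem:obs}
There is $C_2$ with the following property. For every $\nu>0$ there are $B\ge10/a$ and $C_\nu$ such that, for all $\tau\in\R$, $V\in H^2(\R,\C^2)$ and $Z_+,Z_0,Z_-\in\C$,
\begin{equation}\label{obs}
\int e^{-a|y|}|V|^2+(C_2+1)\big(|Z_+|^2+|Z_-|^2\big)\le\nu\int\psi|V'|^2+C_2|Z_0|^2+C_\nu\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal R={}&\int\psi\big|(\cL-\tau\J)V+Z_+\mathbf K_++Z_0\mathbf K_0+Z_-\mathbf K_-\big|^2+\sum_j|\langle\J V,\mathbf T_j\rangle|^2\\
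&+|(\tau-2\lambda)Z_+|^2+|\tau Z_0|^2+|(\tau+2\lambda)Z_-|^2 .
\end{align*}
In case (A0) the numbers $Z_\pm,Z_0$ are taken to be zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:T}, the equation $\cL V^0=-\mathbf K_0$ has at most one solution with $(V^0)'\in L^2$ and $\langle\J V^0,\mathbf T_j\rangle=0$ for all $j$. Put $V^0=0$ if there is none, and let $C_2=1+2\int e^{-a|y|}|V^0|^2$.

Suppose that the claim fails for some $\nu$. Then for each large integer $l$ there is a counterexample $(\tau_l,V_l,Z_l)$ with $B=C_\nu=l$ whose left side equals $1$. So $\mathcal R_l\to0$, $C_2|Z_{l,0}|^2\le1$ and $\int e^{-|y|/l}|V_l'|^2\le1/\nu$. In particular
\[
|V_l(y)|\lesssim_\nu1+|y|^{1/2}e^{|y|/(2l)} .
\]
Along a subsequence, $Z_l\to Z$, and $V_l\to V$ locally uniformly and weakly in $H^1_{loc}$. We have $V'\in L^2$. By dominated convergence, $\langle\J V,\mathbf T_j\rangle=0$ for all $j$, and the left side of \eqref{obs} equals $1$ for $(V,Z)$.

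If $|\tau_l|\to\infty$, then $Z=0$. Also $\tau_lV_l$ is bounded in $H^{-1}_{loc}$, so $V=0$. This is a contradiction. We may therefore assume $\tau_l\to\tau$. Then
\[
(\cL-\tau\J)V=-Z_+\mathbf K_+-Z_0\mathbf K_0-Z_-\mathbf K_-,\qquad (\tau\mp2\lambda)Z_\pm=\tau Z_0=0 .
\]
If $Z_+\ne0$, then $\tau=2\lambda$ and $Z_0=Z_-=0$, which contradicts the last claim of Lemma \ref{lem:profile}. So $Z_+=0$, and $Z_-=0$ by conjugation. If $Z_0=0$, then $V=0$ by Lemma \ref{lem:T}. Otherwise $\tau=0$ and $V=Z_0V^0$. In both cases the left side of \eqref{obs} is at most $1/2$, again a contradiction.
\end{proof}

We use the Fourier transform in time $\widehat h(\tau)=(2\pi)^{-1/2}\int e^{i\tau t}h(t)\,dt$. Let $0\le\vartheta\le1$ be a Lipschitz function of $t$ that vanishes outside $[0,T]$. Put
\begin{equation}\label{FT}
V=(V_1,V_2)=\big(\widehat{\vartheta v},\widehat{\vartheta\bar v}\big),\qquad
(Z_+,Z_0,Z_-)=\big(\widehat{\vartheta b^2},\widehat{\vartheta|b|^2},\widehat{\vartheta\bar b^2}\big).
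\end{equation}
Then $V_2(\tau)=\overline{V_1(-\tau)}$. With $\cF_1=\vartheta\cF+i\dot\vartheta v$, Lemma \ref{lem:frozen} gives
\begin{equation}\label{eqV}
(\cL-\tau\J)V+Z_+\mathbf K_++Z_0\mathbf K_0+Z_-\mathbf K_-=-\Big(\widehat{\cF_1},\widehat{\overline{\cF_1}}\Big).
\end{equation}
In particular $V(\tau)\in H^2$ for almost every $\tau$.

\begin{proposition}\label{prop:decay}
We have
\begin{equation}\label{decay}
\int_0^Tn_1^2\,dt\lesssim X,\qquad \int_0^T\!\!\int\psi(|v|^2+|v_y|^2)\le C_BX .
\end{equation}
Moreover, on $[0,T]$,
\begin{equation}\label{mono}
\Delta\cJ^+\ge-\frac CAX,\qquad \Big|\frac d{dt}\int\chi(y)|w|^2\Big|\le\frac CAX+\negl .
\end{equation}
\end{proposition}

\begin{proof}
We first show that $\mathcal I\lesssim X$. This is clear if $T\le2$. Otherwise take $\vartheta=1$ on $[1,T-1]$ with $|\dot\vartheta|\le1$. Take $\nu=1/(8C_1)$. The constants $B$ and $C_\nu$ of Lemma \ref{lem:obs} then depend only on the waves. We apply \eqref{obs} to \eqref{FT} and integrate in $\tau$. The functions $Z_+,Z_0,Z_-$ have the same $L^2$ norm, so the term $C_2|Z_0|^2$ is absorbed. By Plancherel's theorem and $n^2\lesssim X$,
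\[
\mathcal I\le CX+2\nu\int_0^T\!\!\int\psi|v_y|^2+C_\nu\int\mathcal R\,d\tau .
\]
By \eqref{eqV}, \eqref{Fbound}, \eqref{small} and Corollary \ref{cor:weighted}, we have $\int\mathcal R\,d\tau\le CX+o(1)\mathcal I$. Hence $\mathcal I\le CX+(\frac14+o(1))\mathcal I$, as claimed. Now \eqref{decay} follows from Corollary \ref{cor:weighted}, for every $B$.

The first bound in \eqref{mono} follows from \eqref{decay} and Proposition \ref{prop:virial}. The second follows from the first identity of Lemma \ref{lem:laws}, from $\chi'\lesssim\zeta^2/A$, and from \eqref{Ebound} and \eqref{zeta}.
\end{proof}

\subsection{The mass of a solitary wave}
The bound \eqref{decay} only gives $|\Delta M(R)|\lesssim X$, which is not enough. The next estimate gains a small factor. It takes the place of the condition \eqref{speed}.

\begin{proposition}\label{prop:mass}
Let $B$ be large, $T_0\ge1$ and $2T_0\le t\le T$. Let $\vartheta$ be continuous, equal to $1$ on $[T_0,t-T_0]$, zero outside $[0,t]$, and affine on the two remaining intervals. Then
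\[
\Big|\int\vartheta^2\frac d{dt}\Big(M(R)-\frac{\fe}{2\lambda}\Big)\Big|\le\Big(\frac CB+\frac{C_B}{T_0}\Big)X .
\]
\end{proposition}

\begin{proof}
We use the notation \eqref{FT}, and put
\begin{gather*}
\mathfrak a(\tau)=\Im\int\overline{V_1}\,\widehat{\vartheta K}\,dy,\qquad
\mathfrak b(\tau)=\Im\int\cW\,\overline{V_1}V_2\,dy=\Im\int\cW\,\overline{V_1(\tau)V_1(-\tau)}\,dy,\\
\mathfrak n(\tau)^2=\int e^{-a|y|}(|V|^2+|V'|^2)\,dy+|Z|^2,\qquad \mathfrak f(\tau)^2=\int\psi|\widehat{\cF_1}|^2\,dy .
\end{gather*}
The function $\mathfrak b$ is even. By \eqref{decay}, \eqref{Fbound} and $|\dot\vartheta|\le1/T_0$,
\begin{equation}\label{nf}
\int\mathfrak n^2\,d\tau\lesssim X,\qquad \int\mathfrak f^2\,d\tau\le\big(C_BT_0^{-2}+o(1)\big)X .
\end{equation}
By \eqref{dM2} and Plancherel's theorem,
\begin{equation}\label{m1}
\int\vartheta^2\frac d{dt}M(R)=-\int(\mathfrak a-\mathfrak b)\,d\tau+o(1)X .
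\end{equation}

\emph{Step 1. Frequencies that do not propagate.} Let $\tau\le\kappa^2/2$. The first component of \eqref{eqV} is
\[
(-\partial_y^2+\kappa^2-\tau)V_1-\cV V_1+\big(\widehat{\vartheta K}-\cW V_2\big)=-\widehat{\cF_1}.
\]
We multiply it by $\psi\overline{V_1}$ and integrate in $y$. Since $|\psi'|\le\psi/B$ and $\kappa^2-\tau\ge\kappa^2/2$, the real part gives, for large $B$,
\[
\int\psi(|V_1'|^2+|V_1|^2)\lesssim\mathfrak n^2+\mathfrak f^2 .
\]
In the imaginary part, the symmetric operator $-\partial_y^2-\cV$ leaves only terms that contain $\psi'$. In the term with $\widehat{\vartheta K}-\cW V_2$ we may replace $\psi$ by $1$ with an error $O(\mathfrak n^2/B)$, because $|1-\psi|\le|y|/B$. Therefore
\[
|\mathfrak a-\mathfrak b|\lesssim B^{-1}(\mathfrak n^2+\mathfrak f^2)+\mathfrak f\,(\mathfrak n+\mathfrak f).
\]
By \eqref{nf},
\begin{equation}\label{m2}
\int_{\tau\le\kappa^2/2}|\mathfrak a-\mathfrak b|\,d\tau\le\Big(\frac CB+\frac{C_B}{T_0}\Big)X .
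\end{equation}

\emph{Step 2. Symmetry.} Let $\varsigma(\tau)=\max(-1,\min(1,2\tau/\kappa^2))$. This function is odd, so $\int\varsigma\mathfrak b\,d\tau=0$. Also $1-\varsigma$ vanishes for $\tau\ge\kappa^2/2$. Hence
\begin{equation}\label{m3}
\Big|\int(\mathfrak a-\mathfrak b)\,d\tau-\int\varsigma\mathfrak a\,d\tau\Big|\le2\int_{\tau\le\kappa^2/2}|\mathfrak a-\mathfrak b|\,d\tau .
\end{equation}
In case (A0) we have $\mathfrak a=0$ and $\fe=0$, and the proof is complete.

\emph{Step 3. The internal mode.} We have
\[
\varsigma\,\widehat{\vartheta K}-\widehat{\vartheta K^\sharp}=(\varsigma-1)Z_+K_1+\varsigma Z_0K_0+(\varsigma+1)Z_-\overline{K_2}.
\]
Since $\varsigma(\pm2\lambda)=\pm1$ and $\varsigma(0)=0$, we have $|\varsigma\mp1|\lesssim|\tau\mp2\lambda|$ and $|\varsigma|\lesssim|\tau|$. By \eqref{small} and \eqref{decay}, the three coefficients on the right have $L^2_\tau$ norm at most $(CT_0^{-1}+o(1))X^{1/2}$. With Plancherel's theorem and \eqref{de} we obtain
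\[
\int\varsigma\mathfrak a\,d\tau=\int\vartheta^2\,\Im\!\int\bar vK^\sharp\,dy\,dt+O(X/T_0)=-\frac1{2\lambda}\int\vartheta^2\dot\fe\,dt+O(X/T_0).
\]
Together with \eqref{m1}--\eqref{m3}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:proof}

We restore the index $k$. Let $\chi_k=\chi(x-x_k)$ for $1\le k<N$, and let $\chi_0=1$, $\chi_N=0$. The functions $\varphi_k=\chi_{k-1}-\chi_k$ are nonnegative and sum to $1$. Define the localized masses and momenta
\[
M_k=M(R_k)+\frac12\int\varphi_k|\eps|^2,\qquad P_k=P(R_k)-\frac12\int\varphi_k\Im(\bar\eps\eps_x).
\]
By \eqref{orth}, the conservation of $M$ and $P$, and \eqref{split},
\begin{gather}
\sum_k\Delta M_k=o(1)X,\qquad \sum_k\Delta P_k=o(1)X,\label{total}\\
\Delta\cJ_k^+=-\sum_{l>k}\big(2\Delta P_l+c_k^0\Delta M_l\big)+o(1)X,\qquad 1\le k<N.\label{JMP}
\end{gather}
By \eqref{mono}, \eqref{split} and \eqref{total},
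\begin{equation}\label{slow}
|M_k(t)-M_k(t')|\lesssim\frac{T_0}AX\qquad\text{if }|t-t'|\le2T_0 .
\end{equation}

\emph{Step 1. Expansion of the action.} Let $\widetilde Q_k=e^{i\gamma_k}Q_{p_k^0}(\cdot-x_k)$ and
\[
2\cH(\eps)=\int|\eps_x|^2+\sum_k\int\varphi_k\big(\omega_k^0|\eps|^2-c_k^0\Im(\bar\eps\eps_x)\big)-\sum_k\big(\cN'(\widetilde Q_k)\eps,\eps\big).
\]
The next lemma is proved in Appendix B.

\begin{lemma}\label{lem:action}
We have
\[
E(u)+\sum_k(\omega_k^0M_k+c_k^0P_k)=\sum_k\big(S_{p_k^0}(Q_{p_k^*})+\fe_k\big)+\cH(\eps)+o(1)X .
\]
There is $c_0>0$, independent of $A$, such that $\cH(\eps)\ge c_0\|\eps\|_{H^1}^2-o(1)X$ for all large $A$.
\end{lemma}

The function $p\mapsto S_{p_k^0}(Q_p)$ has a critical point at $p_k^0$, and $|\Delta p_k^*|\lesssim X$. So $\Delta S_{p_k^0}(Q_{p_k^*})=o(1)X$. Since $\Delta E(u)\le0$, Lemma \ref{lem:action} and \eqref{estar} give, after decreasing $c_0$,
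\begin{equation}\label{en1}
c_0\Big(\|\eps\|_{H^1}^2+\sum_k|b_k|^2\Big)\le\sum_k(\omega_k^0\Delta M_k+c_k^0\Delta P_k)+CX_0+o(1)X .
\end{equation}

\emph{Step 2. Reduction to a lower bound on the localized masses.} Summation by parts, \eqref{total} and \eqref{JMP} give
\[
\sum_kc_k^0\Delta P_k=-\frac12\sum_{k<N}(c_{k+1}^0-c_k^0)\Big(\Delta\cJ_k^++c_k^0\sum_{l>k}\Delta M_l\Big)+o(1)X .
\]
Put
\[
\nu_k=\nu_0-\omega_k^0+\frac12\sum_{l<k}c_l^0(c_{l+1}^0-c_l^0),\qquad 1\le k\le N,
\]
where the constant $\nu_0$ is so large that all $\nu_k\ge1$. By \eqref{total}, the value of $\nu_0$ changes $\sum_k\nu_k\Delta M_k$ only by $o(1)X$. Thus \eqref{en1} becomes
\[
c_0\Big(\|\eps\|_{H^1}^2+\sum_k|b_k|^2\Big)+\frac12\sum_{k<N}(c_{k+1}^0-c_k^0)\Delta\cJ_k^++\sum_k\nu_k\Delta M_k\le CX_0+o(1)X .
\]
All coefficients on the left are positive, and $\Delta\cJ_k^+\ge-CX/A$ by \eqref{mono}.

Suppose that, at some time $t$ and for some $\mathcal Y\ge0$, we have $\Delta M_k\ge-\mathcal Y$ for all $k$. Then each term on the left is $O(X_0+X/A+\mathcal Y)$. By \eqref{total} and \eqref{JMP}, the same bound holds for each $\Delta P_k$. It then holds for $\Delta M(R_k)$ and $\Delta P(R_k)$. We have proved
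\begin{equation}\label{red}
\min_k\Delta M_k(t)\ge-\mathcal Y\quad\Longrightarrow\quad\mathcal X(t)\lesssim X_0+\frac XA+\mathcal Y .
\end{equation}

\emph{Step 3. The lower bound.} Let
\[
\mathcal Y_0=X_0+\Big(\frac1B+\frac{C_B}{T_0}+\frac{T_0}A\Big)X .
\]
For $t\le2T_0$, \eqref{slow} and \eqref{red} give $\mathcal X(t)\lesssim\mathcal Y_0$.

Now let $t>2T_0$. After an integration by parts, Proposition \ref{prop:mass} says that two weighted averages of $M(R_k)-\fe_k/(2\lambda_k)$ differ by $O(\mathcal Y_0)$. One is taken over $[0,T_0]$ and the other over $[t-T_0,t]$. By the bound just proved, the first is $M(R_k(0))+O(\mathcal Y_0)$. Hence there is $t'\in[t-T_0,t]$ such that
\[
M_k(t')\ge M(R_k(t'))-\frac{\fe_k(t')}{2\lambda_k}\ge M(R_k(0))-C\mathcal Y_0\ge M_k(0)-C\mathcal Y_0 .
\]
The first inequality uses $\varphi_k\ge0$ and $\fe_k\ge0$. By \eqref{slow}, $\Delta M_k(t)\ge-C\mathcal Y_0$. So \eqref{red} again gives $\mathcal X(t)\lesssim\mathcal Y_0$.

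\emph{Step 4. Conclusion.} We have shown that
\[
X\le CX_0+C\Big(\frac1B+\frac{C_B}{T_0}+\frac{T_0}A\Big)X,
\]
with $C$ independent of $B,T_0,A$. We choose $B$, then $T_0$, then $A$, so that the coefficient of $X$ on the right is at most $1/2$. Next we fix $\alpha$ so that all the preceding estimates hold for small $\delta$ and large $L$. Then
\[
X\lesssim\delta^2+e^{-\theta L}.
\]
By \eqref{init} and \eqref{estar}, also $|p_k-p_k^0|\lesssim\delta+e^{-\theta L/2}$. If $\delta_0$ is small and $L_0$ is large, these bounds and \eqref{gap} strictly improve \eqref{boot}. So \eqref{boot} holds on $[0,T^*)$, and \eqref{orb} follows with $\theta_0=\theta/2$.

Finally let $T^*=\infty$. By \eqref{decay}, $n_1\in L^2(0,\infty)$ for each wave. By Lemma \ref{lem:param}, $p_k^*$ has a limit $p_k^+$. By Lemma \ref{lem:laws} and \eqref{small}, $n^2$ is Lipschitz in $t$, so $n\to0$. Hence $b_k\to0$, $p_k\to p_k^+$, $\dot x_k\to c_k^+$, and $w_k(t,\cdot+x_k)\to0$ in $L^2_{loc}$. As $w_k$ is bounded in $H^1$, this gives \eqref{asy}. \qed

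\section{Proof of Theorems \ref{thm:gdnls} and \ref{thm:nls}}\label{sec:spec}

It remains to show that the waves in question are admissible. In Appendix A we prove that $\det d''<0$ for all the waves in Theorem \ref{thm:nls}, and for the waves of \eqref{gdnls} with
\begin{equation}\label{detcond}
\frac1\sigma-\frac12\ge\frac{1+z}4 .
\end{equation}
This condition always holds if $\sigma\le1$. Throughout this section $\beta=1-\sigma$.

\subsection{A transformed problem}
Let $\rho=\Phi^2$ and $\mathfrak d=\rho\,d/d\rho$, and put
\[
U_+=(1-\mathfrak d)(1-2\mathfrak d)\Pi,\qquad U_-=(1-\mathfrak d)\Pi .
\]
Define $\cA_\pm=-\partial_y^2+\kappa^2+W_\pm$, where $W_\pm=U_\pm-\kappa^2$ if $g=0$, and
\[
W_\pm=\beta s\big[(3\sigma-1)s+\beta c\pm2\sigma\sqrt\omega\,\big],\qquad s=\frac{\Phi^{2\sigma}}{2\sigma+2},
\]
for \eqref{gdnls}.

\begin{lemma}\label{lem:transf}
Consider \eqref{gdnls}, or \eqref{eq} with $g=0$. For $\tau\ne0$, the modes of frequency $\tau$ are in linear bijection with the nonzero solutions of
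\begin{equation}\label{Asys}
\cA_+\phi_+=\tau\phi_-,\qquad \cA_-\phi_-=\tau\phi_+,\qquad \phi_\pm'\in L^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{form}, the linearized equation is
\[
\partial_t\eta_1=-D_+\varpi,\qquad \partial_t\eta_2=-L_+\eta_1-\kk\varpi,\qquad \varpi=D_-\eta_2+\kk\eta_1 .
\]
We complexify this real system and consider solutions proportional to $e^{-i\tau t}$, so that $\partial_t$ is invertible. Eliminating $\eta_1,\eta_2$ gives the equivalent equation
\begin{equation}\label{second}
\varpi_{tt}+D_+(\kk\varpi_t)+\kk D_-\varpi_t=D_-L_+D_+\varpi .
\end{equation}
Here we used $D_-\kk+\kk D_+=D_+\kk+\kk D_-$.

We have $\ell^2=\Pi$, $\ell'=\mathfrak d\Pi$ and $\ell''=2\ell\,\mathfrak d^2\Pi$. The potential $U=\Phi'''/\Phi'$ of $L_+$ satisfies $U\ell=\ell''+3\ell\ell'+\ell^3$, so $U_+=U-6\ell'$. With $M_+=-\partial_y^2+U_+$, expanding both products gives
\begin{align*}
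D_-L_+D_+-D_+M_+D_-={}&\partial_y(U-U_+-6\ell')\partial_y\\
&-2\ell'''+\big((U+U_+)\ell\big)'-(U-U_+)\ell^2=0 .
\end{align*}
Define $\pp=D_-\varpi$, and define $\qq$ by $\qq_t=M_+\pp-\kk\varpi_t$. Then \eqref{second} becomes $\varpi_t=D_+\qq-\kk\pp$. This formula recovers $\varpi$ from $(\pp,\qq)$. So \eqref{second} is equivalent to
\[
\pp_t=D_-(D_+\qq-\kk\pp),\qquad \qq_t=M_+\pp-\kk(D_+\qq-\kk\pp).
\]
This is the complexification of the Hamiltonian system $\pp_t=-\delta H/\delta\qq$, $\qq_t=\delta H/\delta\pp$, with
\[
2H=(M_+\pp,\pp)+\|D_+\qq-\kk\pp\|_{L^2}^2 .
\]
For real $\pp,\qq$ and $\ww=\pp+i\qq$, integration by parts gives
\begin{equation}\label{Ham}
2H=\int\Big|\ww'-\frac{i\kk}2\ww\Big|^2+\Big(U_++\frac{3\kk^2}4\Big)\pp^2+\Big(U_--\frac{\kk^2}4\Big)\qq^2+(\kk'-2\kk\ell)\pp\qq .
\end{equation}
If $g=0$, then $\kk=0$ and $2H=(\cA_+\pp,\pp)+(\cA_-\qq,\qq)$.

For \eqref{gdnls} we have $\Pi=\kappa^2+cs-s^2$, $\mathfrak ds=\sigma s$, $\kk=2\sigma s$ and $\partial_ys=2\sigma\ell s$. The last three terms in \eqref{Ham} then add up to
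\[
\big(\kappa^2+\beta^2cs+\beta(3\sigma-1)s^2\big)|\ww|^2+\beta\sigma s\Re(\Xi\ww^2),\qquad \Xi=2s-c+2i\ell .
\]
Since $\ell'=\sigma s(c-2s)$, we have $\Xi'=-i\kk\Xi$. Also $\Xi(0)=2\sqrt\omega$. Hence the rotation $\ww=\exp(\frac i2\int_0^y\kk)(\tilde\pp+i\tilde\qq)$ gives $\Xi\ww^2=2\sqrt\omega(\tilde\pp+i\tilde\qq)^2$, and
\[
2H=(\cA_+\tilde\pp,\tilde\pp)+(\cA_-\tilde\qq,\tilde\qq).
\]
The rotation is symplectic, so in both cases $\tilde\pp_t=-\cA_-\tilde\qq$ and $\tilde\qq_t=\cA_+\tilde\pp$. Setting $(\tilde\pp,\tilde\qq)=(\phi_+,i\phi_-)e^{-i\tau t}$ gives the equations in \eqref{Asys}.

All these maps preserve the class of bounded functions whose derivatives all decay exponentially. This class contains the modes and the solutions of \eqref{Asys}.
\end{proof}

The system \eqref{Asys} is real, so we may work with real pairs $\phi=(\phi_+,\phi_-)$. Let
\[
\fq_\tau(\phi)=(\cA_+\phi_+,\phi_+)+(\cA_-\phi_-,\phi_-)-2\tau(\phi_+,\phi_-).
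\]
For $\tau=\kappa^2$ this is
\[
\fq(\phi)=\int(\phi_+')^2+(\phi_-')^2+W_+\phi_+^2+W_-\phi_-^2+\kappa^2(\phi_+-\phi_-)^2 .
\]
The form $\fq$ is defined on the space $\mathcal B$ of bounded pairs with $\phi_\pm'\in L^2$ and $\phi_+-\phi_-\in L^2$.

\begin{lemma}\label{lem:count}
Assume that $\cA_\pm\ge0$, and that $\fq$ is positive definite on a subspace of $\mathcal B$ of codimension $j$. Then there are at most $j$ linearly independent modes of positive frequency, and none has $\tau>\kappa^2$.
\end{lemma}

\begin{proof}
For $\tau>\kappa^2$ we use a sign argument; see \cite{KS,CGP} for related results when $g=0$. A nonzero solution of \eqref{Asys} behaves like a nonzero multiple of $(1,-1)e^{-\sqrt{\kappa^2+\tau}\,y}$ as $y\to\infty$. So we may assume $\phi_+>0>\phi_-$ on a maximal interval $(y_0,\infty)$. Either $y_0=-\infty$, or one component, say $\phi_+$, vanishes at $y_0$. The form of $\cA_+$ at $\phi_+\mathbf 1_{y>y_0}\in H^1$ then equals $\tau\int_{y_0}^\infty\phi_+\phi_-<0$. This is impossible.

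A solution with $0<\tau<\kappa^2$ lies in the null space of $\fq_\tau$. Hence solutions with different such $\tau$ are $\fq$-orthogonal, and $\fq(\phi)=(1-\kappa^2/\tau)\fq_0(\phi)\le0$. A solution with $\tau=\kappa^2$ lies in the null space of $\fq$ on $\mathcal B$. So $\fq\le0$ on the span of all these solutions, and this span has dimension at most $j$.
\end{proof}

If $\fq$ is positive definite on $\mathcal B$, then $\cA_\pm\ge0$, as one sees by taking one component to be zero. Condition (A0) then holds.

For the cubic--quintic equation, $\Pi=\kappa^2-\rho/2+\rho^2/3$, $W_+=\rho^2$ and $W_-=-\rho^2/3$. The terms of $\fq$ without derivatives are pointwise positive definite where $\rho^2<2\kappa^2$. This holds for all $y\ne0$ when $\rho(0)\le3/5$, that is, when $\kappa^2\le9/50$. Theorem \ref{thm:nls}(b) is proved.

\subsection{The case $0<\sigma<1$}
For \eqref{gdnls} we normalize $\kappa=1$ by scaling, and put
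\[
\Lambda=\frac{1+z}{1-z},\qquad Y=\Big(\frac{\Phi}{\Phi(0)}\Big)^{2\sigma}=\frac1{1+(1+\Lambda)\sinh^2(\sigma y)} .
\]
Then $s=\sqrt\Lambda\,Y$, and
\begin{gather*}
Y'=2\sigma\ell Y,\qquad \ell^2=(1-Y)(1+\Lambda Y),\qquad \ell'=\sigma Y(\Lambda-1-2\Lambda Y),\\
W_\pm=\beta Y\big[(3\sigma-1)\Lambda Y+\beta(\Lambda-1)\pm\sigma(\Lambda+1)\big].
\end{gather*}
With $\Lambda=0$, these are exactly the formulas for $iu_t+u_{xx}+|u|^{2\sigma}u=0$. We regard that equation as the case $z=-1$.

We use the identity
\begin{equation}\label{ricc}
\int(\phi')^2+W\phi^2=\int(\phi'-\mu\phi)^2+(W-\mu'-\mu^2)\phi^2
\end{equation}
with three choices of the function $\mu$. Direct substitution gives
\begin{align}
\mu&=-\frac{\beta\Lambda Y\ell}{1+\Lambda Y}:&W_--\mu'-\mu^2&=\beta Y\,\frac{\Lambda-1-2\Lambda Y}{1+\Lambda Y},\label{R1}\\
\mu&=\frac{\beta Y\ell}{1-Y}:&W_+-\mu'-\mu^2&=\beta Y\,\frac{\Lambda-1-2\Lambda Y}{1-Y},\label{R2}\\
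\mu&=-\beta\ell:&W_+-\mu'-\mu^2&=2\beta\sigma\Lambda Y-\beta^2.\label{R3}
\end{align}
The second choice is $O(1/|y|)$ at the origin. By Hardy's inequality it is allowed in \eqref{ricc} when $\phi(0)=0$.

Let $0<\sigma<1$. The right side of \eqref{R1} is at least $-\beta Y$, and $W_+-W_-=2\beta\sigma(\Lambda+1)Y$. Using the first choice of $\mu$ for both components, we get
\[
\fq(\phi)\ge\int\beta Y\big(\mathsf m\,\phi_+^2-\phi_-^2\big)+(\phi_+-\phi_-)^2,\qquad \mathsf m=2\sigma(\Lambda+1)-1 .
\]
The integrand is positive definite where $(1-\beta Y)\mathsf m>1$. Since $1-\beta Y>\sigma$ for $y\ne0$, it is enough that $\sigma\mathsf m\ge1$. As $\Lambda+1=2/(1-z)$, this is the condition $z\ge1-4\sigma^2/(1+\sigma)$. So (A0) holds, and Theorem \ref{thm:gdnls}(a) is proved.

\subsection{The case $\sigma>1$}
Now $\beta<0$, and we verify (A1).

\emph{Step 1. The internal mode.} Consider the following three conditions:
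\begin{enumerate}
\item[(i)] $\fq$ is positive definite on $\{\phi\in\mathcal B:\phi_+(0)=0\}$;
\item[(ii)] $\cA_\pm\ge a_\pm$ for constants $a_\pm>0$ with $a_+a_->1/4$;
\item[(iii)] $\int(W_++W_-)=2\beta\int Y\big[(3\sigma-1)\Lambda Y+\beta(\Lambda-1)\big]<0$.
\end{enumerate}
They imply that there is exactly one mode of positive frequency, and that $1/2<\lambda<1$. Indeed, by (i), (ii) and Lemma \ref{lem:count} there is at most one. By (ii), $\fq_{1/2}$ is coercive. By (iii), $\fq$ is negative when $\phi_+=\phi_-$ is a sufficiently wide cutoff function, so $\fq_\tau$ takes negative values for some $\tau<1$. Hence the bottom of the spectrum of $\fq_\lambda$ is $0$ for some $\lambda\in(1/2,1)$. It is an eigenvalue, since the essential spectrum is $[1-\lambda,\infty)$.

If $0\le\Lambda\le1$, then (iii) is clear. The right sides of \eqref{R1} and \eqref{R2} are positive, which gives (i) and $\cA_-\ge1$. By \eqref{R3}, $\cA_+\ge1-\beta^2-2|\beta|\sigma\Lambda$. So (ii) holds when
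\[
\beta^2+2|\beta|\sigma\Lambda<3/4 .
\]
This inequality and \eqref{detcond} hold for all $\Lambda\in[0,1]$ if $\sigma\le5/4$. They hold for all small $\Lambda\ge0$ if $\sigma\le1.85$.

Next fix any $\Lambda_1<\infty$ and let $\sigma\downarrow1$. Uniformly in $\Lambda\in[1,\Lambda_1]$ we have $|W_\pm|\lesssim|\beta|e^{-|y|}$. So (ii), (iii) and \eqref{detcond} hold for $\sigma$ close to $1$. Condition (i) holds as well, because $\phi_+(0)=0$ implies
\[
\int e^{-|y|}(\phi_+^2+\phi_-^2)\lesssim\int(\phi_+')^2+(\phi_+-\phi_-)^2 .
\]

Consequently there is a function $z_*(\sigma)\in(-1,1)$, with the properties stated in Theorem \ref{thm:gdnls}, such that (i)--(iii) and \eqref{detcond} hold for $1<\sigma\le1.85$ and $-1\le z\le z_*(\sigma)$. For these parameters only \eqref{FGR} remains to be checked.

\emph{Step 2. Analytic dependence.} The linearized problem for \eqref{gdnls} depends real-analytically on $z\in(-1,1)$. To include $z=-1$, let $c<0$. A Galilean change of variables and a scaling turn \eqref{gdnls} into \eqref{eq} with $g=\epsilon\rho^\sigma$, $f=\rho^\sigma$ and $\epsilon=2\kappa/|c|$. The wave becomes the one with $p=(1,0)$, namely
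\[
\Phi^{2\sigma}=\frac{2(\sigma+1)}{1+\sqrt{1+\epsilon^2}\cosh(2\sigma y)} .
\]
Condition (A1) is unchanged by this transformation. The new family is analytic in $(\sigma,\epsilon)$, and $\epsilon=0$ corresponds to $z=-1$.

In the range of Step 1 the eigenvalue $\lambda$ is simple. So $\lambda$, the mode and $(\widetilde K_1,\widetilde K_2)$ are locally analytic in the parameters. For small $a>0$, consider
\[
\cL-2\lambda\J:\ \operatorname{sech}(ay)H^2\longrightarrow\operatorname{sech}(ay)L^2 .
\]
This operator is Fredholm, since the constant coefficient system has no characteristic exponent with real part $\pm a$. It is injective by Lemma \ref{lem:count}. Because $2\lambda>\kappa^2$, any solution in \eqref{FGR} with $U'\in L^2$ decays exponentially. So \eqref{FGR} fails exactly when $(\widetilde K_1,\widetilde K_2)$ lies in the range of this operator.

Locally in the parameters we can fix a finite dimensional complement of the range. The component of $(\widetilde K_1,\widetilde K_2)$ in this complement is analytic, and \eqref{FGR} fails exactly where it vanishes. Therefore, along a compact segment on which only one of $\sigma$, $z$ varies, \eqref{FGR} fails either everywhere or at finitely many points.

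\emph{Step 3. The Fermi golden rule.} We use the following result of Cuccagna and Maeda.

\begin{theorem}[{\cite[Section 5]{CM1}, \cite{CM2}}]\label{thm:CM}
Consider $iu_t+u_{xx}+|u|^{2\sigma}u=0$ with $\sigma\ne1$ sufficiently close to $1$, and its internal mode. There is a bounded solution $\Psi$ of $\cL\Psi=2\lambda\J\Psi$ such that $\langle(\widetilde K_1,\widetilde K_2),\Psi\rangle\ne0$.
\end{theorem}

Those papers use real and imaginary parts as coordinates. If $(\xi_1,\xi_2)$ is the internal mode and $(g_1,g_2)$ is the bounded solution in these coordinates, their statement is that
\[
\big\langle\Phi^{2\sigma-1}\big((2\sigma+1)\xi_1^2+\xi_2^2\big),g_1\big\rangle+2\big\langle\Phi^{2\sigma-1}\xi_1\xi_2,g_2\big\rangle\ne0 .
\]
This is the pairing in Theorem \ref{thm:CM}, up to a nonzero factor.

If $U$ were an exponentially decaying solution in \eqref{FGR}, an integration by parts would show that this pairing vanishes. So \eqref{FGR} holds for $z=-1$ and all $\sigma>1$ close to $1$. By Step 2, it holds for $z=-1$ and all $\sigma\in(1,1.85]$ outside a finite set $\Sigma$. This proves Theorem \ref{thm:nls}(a).

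For $\sigma\notin\Sigma$, we apply Step 2 on the segment $-1\le z\le z_*(\sigma)$. It shows that \eqref{FGR} holds outside a finite set $\mathcal Z_\sigma$. This proves Theorem \ref{thm:gdnls}(b). \qed

\section*{Appendix A}

We verify that $\det d''<0$. For \eqref{gdnls} with $\sigma\le1$ this is known \cite{CO,LSS}.

For \eqref{gdnls}, put $s_\pm=\sqrt\omega\pm c/2$, so that $\Pi=(s_+-s)(s+s_-)=\omega-(s-c/2)^2$. By \eqref{polar}, $d=\int\Phi^2\Pi$. Taking $s$ as the variable of integration, we find
\[
d=C_\sigma\int_0^{s_+}s^{\frac1\sigma-1}\sqrt\Pi\,ds=C_\sigma\,\omega\int_0^\pi h\Big(\frac c2+\sqrt\omega\cos\vartheta\Big)\sin^2\vartheta\,d\vartheta,
\]
where $h(s)=s^{1/\sigma-1}\mathbf 1_{s>0}$ and $C_\sigma>0$. For smooth $h$, the last expression satisfies $d_{cc}=\omega d_{\omega\omega}$. This is Darboux's equation for spherical means in dimension four. By approximation it holds for our $h$ as well. Since $d_\omega=M:=M(Q_p)$,
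\[
\det d''=\omega M_\omega^2-M_c^2=\frac{\partial M}{\partial s_+}\,\frac{\partial M}{\partial s_-}.
\]
The substitution $s=s_+Y$ gives
\[
M=\frac{C_\sigma}2\,s_+^{\frac1\sigma-\frac12}\int_0^1Y^{\frac1\sigma-1}(1-Y)^{-\frac12}(s_+Y+s_-)^{-\frac12}\,dY .
\]
Clearly $\partial M/\partial s_-<0$. Applying $s_+\partial/\partial s_+$ multiplies the integrand by
\[
\frac1\sigma-\frac12-\frac{s_+Y}{2(s_+Y+s_-)}>\frac1\sigma-\frac12-\frac{1+z}4 .
\]
So $\partial M/\partial s_+>0$ under \eqref{detcond}, and $\det d''<0$.

If $g=0$, then $d=d_0(\kappa^2)$ with $d_0'=M$, and $\det d''=-\frac12d_0'd_0''$. It suffices to check that $M$ has positive derivative in $\kappa$. For the pure power, $M$ is a multiple of $\kappa^{2/\sigma-1}$, and $\sigma<2$. For the cubic--quintic equation, let $\rho_1<\rho_2$ be the zeros of $\Pi$. Then
\[
M=\frac{\sqrt3}2\int_0^1(1-Y)^{-\frac12}\Big(\frac{\rho_2}{\rho_1}-Y\Big)^{-\frac12}dY,
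\]
and $\rho_2/\rho_1$ has negative derivative in $\kappa$.

\section*{Appendix B}

\begin{proof}[Proof of Lemma \ref{lem:pointwise}]
Write $\tilde g(u)=g(|u|^2)$ and $\tilde f(u)=f(|u|^2)u$. Then
\[
\mathcal D(w)=i\varrho\,w_x+i\big[\tilde g(R+w)-\tilde g(R)\big]R_x+\big[\tilde f(R+w)-\tilde f(R)-\tilde f(w)\big],
\]
with $\varrho=\tilde g(R+w)-\tilde g(w)$. Since $\tilde g$ is locally H\"older continuous of order $\sigma'$, we have $|\varrho|\lesssim|R|^{\sigma'}$. The bound on $\cN(w)$ is immediate.

In case (A1), $\tilde g$ and $\tilde f$ are $C^2$. So the last two terms of $\mathcal D(w)$ are $O((|R|+|R_x|)|w|)$, and $|\cN_2(w)|\lesssim|w|(|w|+|w_x|)$. The lemma follows.

In case (A0) we have $|R|=\Phi$, $|R_x|\lesssim\Phi$ and $|\partial_jR|\lesssim(1+|y|)\Phi$. Where $|w|\le\Phi/2$, Taylor's formula gives
\[
|\mathcal D(w)-i\varrho\,w_x|\lesssim\Phi^{2\sigma}|w|,\qquad |\cN_2(w)|\lesssim\Phi^{2\sigma-1}|w|(|w|+|w_x|),
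\]
and there $\Phi^{2\sigma-1}|w|\lesssim|w|^{\sigma'}$. Where $|w|>\Phi/2$, we have
\[
|\mathcal D(w)-i\varrho\,w_x|\lesssim\Phi|w|^{2\sigma},\qquad |\cN_2(w)|\lesssim|w|^{2\sigma}(|w|+|w_x|),
\]
and there $\Phi|w|^{2\sigma}\lesssim\Phi^{\sigma'}|w|$. The lemma follows in both regions.
\end{proof}

\begin{proof}[Proof of \eqref{H1small}]
Let $\mathbf R=\sum_kR_k$. The map $u\mapsto s(|u|^2)\bar u$ is locally Lipschitz. We expand $E(\mathbf R+\eps)$, integrate by parts in the terms where $\eps_x$ multiplies a function of $\mathbf R$ alone, and use \eqref{boot}. This gives
\[
E(u)=E(\mathbf R)+\frac12\|\eps_x\|_{L^2}^2+O(\alpha)(1+\|\eps_x\|_{L^2}).
\]
Both $E(\mathbf R)$ and $E(u_0)$ equal $\sum_kE(Q_{p_k^0})+o(1)$, and $E(u)\le E(u_0)$. Hence $\|\eps_x\|_{L^2}=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:action}]
We cut $\R$ at the midpoints between the $x_k$. On the piece containing $x_k$ we apply Lemma \ref{lem:pointwise} with $w=\mathsf t\eps+\sum_{l\ne k}R_l$, where $0\le\mathsf t\le1$. This gives
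\[
\Big\|\cN(\mathbf R+\mathsf t\eps)-\sum_k\cN(R_k)-\mathsf t\sum_k\cN'(\widetilde Q_k)\eps\Big\|_{L^2}\le o(1)\|\eps\|_{H^1}+\negl .
\]
We insert this in $E(u)-E(\mathbf R)=\int_0^1(E'(\mathbf R+\mathsf t\eps),\eps)\,d\mathsf t$. Since $E(\mathbf R)=\sum_kE(R_k)+\negl$, we obtain
\[
E(u)=\sum_k\big[E(R_k)+(E'(R_k),\eps)\big]+\frac12\|\eps_x\|_{L^2}^2-\frac12\sum_k\big(\cN'(\widetilde Q_k)\eps,\eps\big)+o(1)X .
\]
By \eqref{defr} and \eqref{orth}, $(E'(R_k),\eps)=O(|b_k|^2\|\eps\|_{L^2})+\negl=o(1)X$. Also $S_{p_k^0}(R_k)=S_{p_k^0}(Q_{p_k^*})+\fe_k$. This proves the expansion.

For the lower bound, fix a large number $D$. Choose functions $\vartheta_0,\dots,\vartheta_N$ with $\sum_k\vartheta_k^2=1$ and $|\vartheta_k'|\lesssim1/D$. For $k\ge1$ we require $\vartheta_k=1$ on $|x-x_k|\le D$ and $\vartheta_k=0$ on $|x-x_k|\ge2D$. Then
\[
\cH(\eps)=\sum_{k=0}^N\cH(\vartheta_k\eps)+O(D^{-1})\|\eps\|_{H^1}^2 .
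\]
On the support of $\vartheta_0$, the coefficients of $\cN'(\widetilde Q_k)$ are $O(e^{-aD})$. The rest of the integrand of $\cH$ is a convex combination of positive definite forms in $(\eps,\eps_x)$, because $4\omega_k^0>(c_k^0)^2$.

On the support of $\vartheta_k$, $k\ge1$, we have $\varphi_k=1+O(D/A)+o(1)$. So $2\cH(\vartheta_k\eps)$ is the form of $L_{p_k^0}$, after a translation and a phase rotation, up to an error $(O(D/A)+o(1))\|\eps\|_{H^1}^2$. By \eqref{orth}, $\vartheta_k\eps$ satisfies the orthogonality conditions of Proposition \ref{prop:coer} up to $(O(e^{-aD})+o(1))\|\eps\|_{L^2}+\negl$. We apply that proposition and sum over $k$. Taking first $D$ and then $A$ large gives the lower bound.
\end{proof}

\end{document}
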